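\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{ques}{Question}[section]
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\TT{{\mathbb T}}
\def\cO{{\mathcal O}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}
\def\cT{{\mathcal T}}
\def\fM{{\mathfrak M}}
\def\tM{\widetilde{\mathcal M}}
\def\rot{\mathrm{rot}}
\def\fr{\mathrm{fr}}
\def\Len{\mathrm{Len}}
\def\Leb{\mathrm{Leb}}

\title[Non-uniquely ergodic Mather sets]
{Minimal non-uniquely ergodic Mather sets for open sets of Lagrangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider mechanical Lagrangians on a closed manifold, with the
$C^2$-topology. For a generic Lagrangian, the Mather set of a given
cohomology class is uniquely ergodic, and no class has infinitely many
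ergodic minimizing measures. A question going back to Ma\~n\'e asks whether,
generically, every ergodic minimizing measure is uniquely ergodic. We show
that the answer is negative, already on the $3$-torus and on the surface of
genus two. More precisely, there are open sets in which every Lagrangian has
(1) uncountably many minimal Mather sets carrying several ergodic measures,
(2) uniformly recurrent minimizing orbits without a rotation vector,
(3) a Mather set modelled on each interval exchange with a given permutation
and rationally independent lengths.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting: Minimizing measures of generic Lagrangians}

Let $L$ be an autonomous Tonelli Lagrangian on a closed connected manifold
$M$. Mather \cite{Mat} attached to each $c\in H^1(M;\RR)$ the set $\fM(c)$ of
invariant probability measures of the Euler--Lagrange flow which minimize
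$\int (L-\omega)\,d\mu$, where $\omega$ is a closed form in the class $c$.
The closure $\tM(c)\subset TM$ of the union of their supports is the
\emph{Mather set}. For twist maps and for geodesic flows on $\TT^2$ these
objects are well understood: the support of an ergodic minimizing measure is
a periodic orbit or is modelled on an irrational rotation (see \cite{Ba1}).
In both cases the measure is \emph{uniquely ergodic}, that is, its support
carries no other invariant probability measure.

Nothing of this kind is true for all Lagrangians, because the recurrent
dynamics of any vector field $X$ is minimizing for $\frac12|v-X(x)|^2$
(Ma\~n\'e \cite{Ma1}). This led Ma\~n\'e \cite{Ma2} to study generic
properties. A property is \emph{generic} if, for every $L$, it holds for
$L+\psi$ when $\psi$ belongs to a residual subset of $C^\infty(M)$. Two
kinds of results are known.
\begin{itemize}
\item For a fixed class $c$, and also for a residual set of classes, a
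generic Lagrangian has only one minimizing measure, which is therefore
uniquely ergodic \cite{Ma2}; see also \cite{Zh}. Ma\~n\'e conjectured that for
a fixed class this measure lives on a periodic orbit or an equilibrium; see
\cite{Co} for surfaces and the $C^2$-topology.
\item For all classes at once, a generic Lagrangian has at most $1+b_1(M)$
ergodic measures in $\fM(c)$, where $b_1(M)=\dim H^1(M;\RR)$. This is due to
Bernard and Contreras \cite{BC}; see \cite{CM} for geodesic flows.
\end{itemize}

Does generic unique ergodicity extend to all classes at once? This question
goes back to Ma\~n\'e \cite{Ma2}. It has to be restricted to ergodic
measures. Indeed, in Hedlund's example \cite{He,Ba2} and on surfaces of
higher genus \cite{Mas}, disjoint closed geodesics are persistently
minimizing for the same class, and so are their convex combinations. In these
examples each ergodic component is still uniquely ergodic. So the question is
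the following.
\begin{quote}
\emph{Is it true that, for a generic Lagrangian, every ergodic minimizing
measure is uniquely ergodic?}
\end{quote}
To our knowledge it has remained open. The theorem of Bernard and Contreras
bounds the number of ergodic measures, but does not say whether two of them
can have the same support.

We answer the question in the negative. For a smooth Riemannian metric $g$
and a smooth function $U$ on $M$, put
\[
L_{g,U}(x,v)=\tfrac12|v|_g^2+U(x).
\]

\begin{theo}\label{t.main}
Let $k\geq2$. Assume that $\dim M\geq3$ and $b_1(M)\geq 2k-1$, or that
$\dim M=2$ and $b_1(M)\geq 2k$. Then there is a non-empty $C^2$-open set
$\cO$ of pairs $(g,U)$ with the following property. For every
$(g,U)\in\cO$, the Lagrangian $L_{g,U}$ has uncountably many pairwise
disjoint Mather sets, each of which
\begin{enumerate}
\item is minimal;
\item carries exactly $k$ ergodic probability measures, and their rotation
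vectors are linearly independent;
\item has a residual subset of points whose orbits have no asymptotic
rotation vector.
\end{enumerate}
If $b_1(M)\geq 2k$, the same conclusion holds for the geodesic flows of a
non-empty $C^2$-open set of Riemannian metrics.
\end{theo}

Fixing $g$, we get an open set of potentials for which generic unique
ergodicity fails. The case $k=2$ covers the tori $\TT^n$, $n\geq3$, and the
orientable surfaces of genus at least two. Our Mather sets have energy larger
than $\max(-U)$. At such energies the flow is a reparametrized geodesic flow,
so by \cite{Ba1} the torus $\TT^3$ cannot be replaced by $\TT^2$.

\subsection{Presentation of the main results}

One step of the proof, Proposition~\ref{p.principle}, follows a scheme of
Bonatti and Shinohara \cite{BS}. They
construct minimal, non-uniquely ergodic chain recurrence classes of
$C^1$-generic diffeomorphisms from a property which is \emph{viral} in the
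sense of \cite{Bo}: it allows an arbitrarily small modification after which
it holds again. They follow a finite family of periodic orbits along
infinitely many such modifications. The changes are kept below the
``independence radius'' of the periodic measures, so that the limit measures
remain independent. Other requirements, imposed one at a time, force the
limit set to be minimal.

In \cite{BS} a modification is a perturbation of the diffeomorphism. We
cannot perturb the Lagrangian in this way, since a small potential makes the
minimizing measure of a given class unique. Instead we keep the Lagrangian
fixed and let the cohomology class vary. This is why
Theorem~\ref{t.main} holds on an open set and not only on a residual subset
of it. For this to work, the Mather sets of one Lagrangian must run through a
family of combinatorial models which is large enough to contain minimal,
non-uniquely ergodic ones. Interval exchanges form such a family (the notation is recalled
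in Section~\ref{ss.iet}).

\begin{theo}\label{t.universal}
Let $\pi$ be an irreducible permutation of $d\geq2$ letters. Assume that
$\dim M\geq3$ and $d\leq b_1(M)+1$, or that $\dim M=2$, $\pi$ is symmetric,
$d$ is even and $d\leq b_1(M)$. Then there is a non-empty $C^2$-open set
$\cO$ of pairs $(g,U)$ with the following property. For every $(g,U)\in\cO$
and every probability vector $\lambda\in\RR^d$ with rationally independent
entries, there is $c\in H^1(M;\RR)$ such that:
\begin{itemize}
\item $\tM(c)$ is minimal and has a compact global cross-section $Z$;
\item there is a continuous map $h\colon Z\to[0,1]$ which, once countably
many fibers are removed, is a topological conjugacy from the return map to
the interval exchange $T_\lambda$;
\item $h$ induces a bijection between the invariant probability measures of
the return map and those of $T_\lambda$.
\end{itemize}
\end{theo}

To prove Theorem~\ref{t.universal} we confine the minimizing orbits near a
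graph, as in \cite{He,Ba2,BB}. The graph is drawn on a ribbon surface on
which these orbits cannot cross, and this determines their itineraries from
the number of passages along each edge. In dimension at least three, the
absence of crossings comes from normal hyperbolicity combined with Mather's
graph theorem, an argument used in \cite{BKZ} for invariant cylinders. The
energy supplies one parameter which is not seen by homology, and this allows
$d=b_1(M)+1$.

Minimal interval exchanges with several ergodic measures are classical: see
Keane \cite{Ke2}, Sataev \cite{Sa}, and Katok \cite{Ka} for the upper bound
on the number of measures. We do not claim their existence as new. The viral
scheme gives a short proof of the precise version which we need. What is new
is Theorem~\ref{t.universal} and its consequence, Theorem~\ref{t.main}.

\subsection{Questions}

\subsubsection{Fewer parameters?}
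We only treat autonomous Lagrangians, and we need $b_1(M)\geq3$.

\begin{ques}
Do minimal non-uniquely ergodic Mather sets occur for open sets of
time-periodic Lagrangians on $\TT^2$, or of autonomous Lagrangians on some
manifold with $b_1(M)\leq2$?
\end{ques}

\subsubsection{Other supports?}
We obtain about $b_1(M)/2$ ergodic measures with a common support, while the
bound of \cite{BC} is $1+b_1(M)$. Moreover, our supports are all minimal,
unlike some of the classes found in \cite{BS}.

\begin{ques}
How many ergodic minimizing measures can persistently share their support?
Can such a support persistently fail to be minimal?
\end{ques}

\subsection{Organization of the paper}
Section~\ref{s.pre} collects the facts we use about Mather sets and interval
exchanges. Section~\ref{s.comb} contains no Lagrangian: it gives a criterion
for minimality and the viral construction. In Section~\ref{s.lag} we build
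the open set $\cO$ and prove the two theorems.

\section{Preliminaries}\label{s.pre}

\subsection{Mather sets and calibrating forms}\label{ss.mather}

Let $L=L_{g,U}$. Invariant measures are understood to have compact support
in $TM$. They give zero integral to $du$ for every $C^1$ function $u$ on $M$.
The \emph{rotation vector} $\rot(\mu)\in H_1(M;\RR)$ is defined by
$\langle[\omega],\rot(\mu)\rangle=\int\omega\,d\mu$. We put
\[
\alpha(c)=-\min_\mu\int(L-\omega)\,d\mu,\qquad [\omega]=c,
\]
where $\mu$ runs over the invariant probability measures. We use two known
results.
\begin{itemize}
\item (Mather \cite{Mat}.) The function $\alpha$ is convex and superlinear.
Its subdifferential at $c$ is $\{\rot(\mu):\mu\in\fM(c)\}$.
\item (Fathi--Siconolfi \cite{FS}.) The number $\alpha(c)$ is the least $a$
for which there is a $C^1$ function $u$ with
$\frac12|\omega+du|_g^2-U\leq a$ on $M$. In particular
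$\alpha(0)\leq\max(-U)$.
\end{itemize}
If $u$ is such a function for $a=\alpha(c)$, we call $\xi=\omega+du$ a
\emph{calibrating form}. Put $\rho=\sqrt{2(\alpha(c)+U)}$, so that
$|\xi|_g\leq\rho$. Writing $\xi^\sharp$ for the dual vector field, we have
\begin{equation}\label{e.fenchel}
L(x,v)+\alpha(c)-\xi_x(v)=\tfrac12|v-\xi^\sharp(x)|_g^2
+\tfrac12\bigl(\rho(x)^2-|\xi_x|_g^2\bigr)\geq0 .
\end{equation}
Hence an invariant probability measure belongs to $\fM(c)$ if and only if it
is supported in
\begin{equation}\label{e.contact}
\{(x,v): v=\xi^\sharp(x),\ |\xi_x|_g=\rho(x)\}.
\end{equation}
So $\tM(c)$ is a graph over its projection to $M$, it lies in the energy
level $\frac12|v|_g^2-U=\alpha(c)$, and all the invariant probability
measures on it belong to $\fM(c)$.

A \emph{$c$-curve} is the projection to $M$ of an orbit in $\tM(c)$. The
\emph{weighted length} of a path $\gamma$ is
$\Len(\gamma)=\int\rho\,|\dot\gamma|_g\,dt$. We have
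\begin{equation}\label{e.calib}
\Bigl|\int_\gamma\xi\Bigr|\leq\Len(\gamma)\ \text{ for all paths},\qquad
\xi(\dot\gamma)=\rho\,|\dot\gamma|_g=\rho^2\ \text{ on $c$-curves}.
\end{equation}

We need Mather's Lipschitz graph theorem with a uniform constant. We recall
the proof from \cite{Fa} to make the uniformity visible.

\begin{lemm}\label{l.graph}
Let $(g,U)$ vary in a $C^2$-bounded set whose metrics are uniformly positive
definite, and let $\alpha(c)\leq5$. Then $\tM(c)$ is the graph of a Lipschitz
section of $TM$ over its projection, with a constant independent of $(g,U)$
and $c$.
\end{lemm}

\begin{proof}
Speeds are uniformly bounded. So there are a finite atlas and a uniform
$\tau>0$ such that, for every $c$-curve $\gamma$, the arc
$\gamma([-\tau,\tau])$ lies well inside a chart. Let $x=\gamma(0)$ and let
$\Phi$ be a primitive of $\xi$ in this chart. For small $z$, integrate
\eqref{e.fenchel} along the path $\gamma(t)+(1+t/\tau)z$, $t\in[-\tau,0]$.
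Equality holds for $z=0$, and the first variation of the action is
$\xi_x(z)$. Therefore $\Phi(x+z)-\Phi(x)-\xi_x(z)\leq C|z|^2$, where $C$ only
depends on the $C^2$-bounds. The same argument on $[0,\tau]$ bounds this
quantity from below by $-C|z|^2$.

Let $x_1,x_2$ be nearby points of the projection of $\tM(c)$, and let
$|z|=|x_2-x_1|$. Apply the two-sided estimate to the pairs $(x_1,x_2)$,
$(x_1,x_2+z)$ and $(x_2,x_2+z)$. We get
$|(\xi_{x_1}-\xi_{x_2})(z)|\leq6C|z|^2$, which gives the Lipschitz bound.
\end{proof}

\subsection{Interval exchanges}\label{ss.iet}

A permutation $\pi$ of $\{1,\dots,d\}$ is \emph{irreducible} if it preserves
none of the sets $\{1,\dots,j\}$, $1\leq j<d$. Define an antisymmetric
integer matrix $\Omega$ by
\[
(\Omega\lambda)_e=\sum_{\pi(f)<\pi(e)}\lambda_f-\sum_{f<e}\lambda_f .
\]
Given $\lambda\in\RR^d$ with positive entries, cut $[0,\sum\lambda_e)$ into
consecutive half-open intervals $I_1,\dots,I_d$ of lengths $\lambda_e$. The
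\emph{interval exchange} $T_\lambda$ is the translation by
$(\Omega\lambda)_e$ on $I_e$. We use Keane's theorem \cite{Ke1}: if $\pi$ is
irreducible and the $\lambda_e$ are rationally independent, then every orbit
of $T_\lambda$ is dense.

The \emph{frequency vector} of a finite $T_\lambda$-invariant measure $\mu$
is $\fr(\mu)=(\mu(I_e))_e$. The function $h_\mu(x)=\mu([0,x))$ satisfies
\begin{equation}\label{e.distr}
h_\mu(T_\lambda x)-h_\mu(x)=(\Omega\,\fr(\mu))_e\qquad(x\in I_e).
\end{equation}
Integrating against another invariant measure $\mu'$, we obtain
\begin{equation}\label{e.iso}
\fr(\mu')^{\top}\Omega\,\fr(\mu)=0 .
\end{equation}

The \emph{symmetric} permutation is $\pi(e)=d+1-e$. For it,
$\Omega_{ef}=\mathrm{sign}(f-e)$. If $d=2k$, this matrix is invertible.
Indeed, $\Omega x=0$ gives $x_e+x_{e+1}=0$ by subtracting consecutive rows,
and then $x_2=0$ by the first row. So in this case \eqref{e.iso} shows that
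the frequency vectors of the invariant measures span a space of dimension at
most $k$.

\section{Combinatorial principles for minimal sets with several ergodic
measures}\label{s.comb}

\subsection{A criterion for minimality}

The return maps of our Mather sets will be of the following kind.

\begin{defi}
An \emph{ordered exchange of type $\pi$} is a homeomorphism $P$ of a compact
set $Z\subset\RR$, together with a partition of $Z$ into compact sets
$Z_1,\dots,Z_d$, such that:
\begin{itemize}
\item $P$ is increasing on each $Z_e$;
\item $Z_e$ lies to the left of $Z_f$ if $e<f$;
\item $P(Z_e)$ lies to the left of $P(Z_f)$ if $\pi(e)<\pi(f)$.
\end{itemize}
\end{defi}

\begin{prop}\label{p.minimal}
Let $P$ be an ordered exchange of irreducible type $\pi$. Suppose that it has
an invariant probability measure $\nu$ such that the numbers
$\lambda_e=\nu(Z_e)$ are rationally independent. Then there are a continuous
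map $h\colon Z\to[0,1]$ and a countable set $D$ such that, with
$Z'=Z\setminus h^{-1}(D)$:
\begin{enumerate}
\item $Z'$ is invariant, and $h\colon Z'\to[0,1]\setminus D$ is a
homeomorphism which conjugates $P$ to $T_\lambda$ and sends $Z'\cap Z_e$ into
$I_e$;
\item every $P$-invariant probability measure is carried by $Z'$, and $h$
induces a bijection between these measures and those of $T_\lambda$;
\item all these measures have the same support, which is a minimal set.
\end{enumerate}
\end{prop}

\begin{proof}
Put $h(z)=\nu((-\infty,z])$. The order conditions give
$h(Pz)=h(z)+(\Omega\lambda)_e$ for $z\in Z_e$. Thus for $j\geq1$ we have
$h(P^jz)-h(z)=m^\top\Omega\lambda$, where $m\neq0$ is the non-negative
integer vector which counts the visits to the sets $Z_e$.

We claim that this number is not zero. Otherwise $m^\top\Omega=0$, by
rational independence. Consider the vector $x_f=\pi(f)-f$. By irreducibility,
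$\sum_{f<e}x_f\geq0$ with equality only for $e=1$, and
$\sum_{\pi(f)<\pi(e)}x_f\leq0$ with equality only for $\pi(e)=1$. As
$\pi(1)\neq1$, all the entries of $\Omega x$ are negative. Hence
$m^\top\Omega x<0$, which proves the claim.

So no orbit returns to a fiber of $h$. By Poincar\'e recurrence, every fiber
has measure zero for every invariant probability measure. In particular $\nu$
has no atoms, $h$ is continuous, and $h(Z_e)=\overline{I_e}$.

Since $h$ is monotone, only countably many fibers contain more than one
point. Let $D\subset\RR$ be a countable set which contains the corresponding
values and the endpoints of the $I_e$, and is invariant under the
translations by $\pm(\Omega\lambda)_e$. Then $Z'$ is invariant and $h$ is a
bijective conjugacy on $Z'$. Its inverse is continuous, because $Z$ is
compact and the fibers over $[0,1]\setminus D$ are single points. This proves
(1). The set $h^{-1}(D)$ is null for the invariant measures of $P$. The set
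$D$ is null for those of $T_\lambda$, which has no periodic orbit. This
proves (2).

Finally, a non-empty compact invariant subset of $Z$ carries an invariant
probability measure, so it meets $Z'$. By (1) and Keane's theorem, it
contains $\overline{Z'}$. Hence $\overline{Z'}$ is minimal and is the support
of every invariant probability measure.
\end{proof}

\subsection{A viral property}

In the rest of this section $d=2k\geq4$ and $\pi$ is symmetric.

If $\lambda$ is rational, $T_\lambda$ has finite order. A \emph{cylinder} is
then the non-empty set of all the points which have a given itinerary through
$I_1,\dots,I_d$, up to a shift. There are finitely many cylinders. Each one
is invariant and is a finite union of intervals. The \emph{weight} of a
cylinder $C$ is the vector $\fr(\Leb|_C)$. The weights add up to $\lambda$.

\begin{lemm}\label{l.cyl}
The weights of the cylinders are linearly independent. In particular there
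are at most $k$ cylinders.
\end{lemm}

\begin{proof}
Let $a_j$ be the weight of $C_j$, and suppose $\sum x_ja_j=0$. For small
$t\neq0$, the invariant measure $\mu=\sum(1+tx_j)\Leb|_{C_j}$ has a positive
density, and $\fr(\mu)=\lambda$. So $h_\mu$ is an increasing homeomorphism
which preserves each $I_e$. By \eqref{e.distr} it commutes with $T_\lambda$.
It therefore preserves itineraries, and $h_\mu(C_j)=C_j$. This gives
$\mu(C_j)=\Leb(C_j)$, that is, $x_j=0$. The last assertion follows from
\eqref{e.iso}.
\end{proof}

\begin{defi}
A vector $\lambda\in\QQ^d$ with positive entries has \emph{property $(V)$} if
$T_\lambda$ has $k$ cylinders.
\end{defi}

The vector $(1,\dots,1)$ has property $(V)$, since in this case $T_\lambda$
swaps $I_e$ and $I_{d+1-e}$. The next lemma says that the property is viral.

\begin{lemm}\label{l.viral}
Let $\lambda$ have property $(V)$, with weights $a_1,\dots,a_k$. Let $q$ be a
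non-zero linear form on $\RR^d$. Then there are vectors $\lambda'$ with
property $(V)$ and $q(\lambda')\neq0$, whose weights $a'_1,\dots,a'_k$ are
arbitrarily close to $a_1,\dots,a_k$.
\end{lemm}

\begin{proof}
{\bf Step 1: Preparation.}
Let $m_i$ be the integer vector which counts the letters in one minimal
period of the itinerary of the $i$-th cylinder. Then $a_i$ is a positive
multiple of $m_i$, and $m_i^\top\Omega\lambda=0$ because the orbits are
bounded. The $k$ rational linear forms $x\mapsto m_i^\top\Omega x$ are
independent, by Lemma~\ref{l.cyl}. So the rational subspaces
\[
H_j=\{x: m_i^\top\Omega x=0\text{ for all }i\neq j\},\qquad j=1,\dots,k,
\]
span $\RR^d$. Choose $j$ and a rational $x\in H_j$ with $q(x)\neq0$. Put
$\lambda'=\lambda+tx$, where $t$ is a small rational number such that
$q(\lambda')\neq0$.

{\bf Step 2: Persistence.}
Let $i\neq j$, and let $e_0\dots e_{p-1}$ be a minimal period of the $i$-th
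itinerary. Since $m_i^\top\Omega\lambda'=0$, the points which have this
itinerary under $T_{\lambda'}$ form the set
\[
J=\bigcap_{0\leq r<p}\Bigl(I_{e_r}(\lambda')-\sum_{l<r}(\Omega\lambda')_{e_l}
\Bigr).
\]
This is an interval whose length depends continuously on $t$ and is positive
for $t=0$. So the $i$-th cylinder persists, and its weight $a'_i=|J|\,m_i$ is
close to $a_i$.

{\bf Step 3: Recovery.}
The vector $\lambda'-\sum_{i\neq j}a'_i$ is close to $a_j$, so it is not
zero. Thus $T_{\lambda'}$ has at least one more cylinder. By
Lemma~\ref{l.cyl} it has exactly one more, and this vector is its weight.
\end{proof}

\subsection{A principle for non-unique ergodicity}

We now iterate the viral step, controlling the independence of the limit
measures as in \cite{BS}.

\begin{prop}\label{p.principle}
Given countably many proper subspaces of $\RR^d$, there is a probability
vector $\lambda$ outside all of them such that:
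\begin{itemize}
\item the entries of $\lambda$ are rationally independent;
\item $T_\lambda$ has exactly $k$ ergodic probability measures, and their
frequency vectors are linearly independent.
\end{itemize}
\end{prop}

\begin{proof}
Let $(q_n)_{n\geq1}$ be a sequence of non-zero linear forms which includes
all the non-zero integer forms and, for each given subspace, a form vanishing
on it. Starting from $(1,\dots,1)$, Lemma~\ref{l.viral} gives inductively
vectors $\lambda^n$ with property $(V)$, and nested closed balls
$\mathcal B_n\subset(\RR^d)^k$ whose radii tend to $0$, such that:
\begin{itemize}
\item the center of $\mathcal B_n$ is the tuple of weights
$(a^n_1,\dots,a^n_k)$ of $\lambda^n$;
\item every tuple in $\mathcal B_n$ is linearly independent, and its sum has
positive entries and is not in $\ker q_n$.
\end{itemize}
Let $(a_1,\dots,a_k)$ be the common point of these balls, and let
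$\lambda=\sum a_i=\lim\lambda^n$. Then $\lambda$ avoids the given subspaces
and has rationally independent entries.

Let $C^n_i$ be the cylinder of weight $a^n_i$. Along a subsequence, its
indicator function has a weak-$*$ limit $f_i$ in $L^\infty(\RR)$. For every
continuous $\varphi$, the functions $\varphi\circ T_{\lambda^n}$, extended by
zero, converge in $L^1$ to $\varphi\circ T_\lambda$. Hence $f_i\,\Leb$ is
$T_\lambda$-invariant, and its frequency vector is $a_i$. Since the $a_i$ are
independent, $T_\lambda$ has at least $k$ ergodic probability measures.

Suppose that two finite invariant measures $\mu,\mu'$ have the same frequency
vector. They have no atoms, so $h_\mu-h_{\mu'}$ is continuous. This function
is invariant by \eqref{e.distr}, hence constant by Keane's theorem, and it
vanishes at $0$. Thus $\mu=\mu'$. It follows that the frequency vectors of
distinct ergodic probability measures are linearly independent. By
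\eqref{e.iso} there are at most $k$ of them. Finally, we rescale $\lambda$ to
a probability vector.
\end{proof}

\section{Open sets of Lagrangians with prescribed Mather sets}\label{s.lag}

In this section $M$, $\pi$ and $d$ are as in Theorem~\ref{t.universal}, and
$n=\dim M$.

\subsection{The model Lagrangian}\label{ss.model}

\subsubsection{The ribbon}
Take rectangles $B_e=[-\ell_e-1,\ell_e+1]\times[-1,1]$, $e=0,\dots,d$, with
coordinates $(\theta,y)$. We glue them to two discs $Q^+$ and $Q^-$ to form
an oriented surface $S$, keeping $\theta$ directed to the right and $y$
upwards.
\begin{itemize}
\item $B_0$ arrives at the left side of $Q^+$. The rectangles
$B_1,\dots,B_d$ leave from its right side, in this order from bottom to top.
\item $B_1,\dots,B_d$ arrive at the left side of $Q^-$, ordered from bottom
to top by the values $\pi(e)$. The rectangle $B_0$ leaves from its right
side.
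\end{itemize}
Cutting $S$ along the arcs $J_e=\{\theta=0\}\subset B_e$ gives two discs
$D^\pm\supset Q^\pm$.

The surface $S$ retracts to a graph $G\subset\operatorname{int}S$ with one
vertex in each of $Q^\pm$ and with smooth edges $G_0,\dots,G_d$. We require
that $G\cap B_e=\{y=0\}\subset G_e$, and that the edges leave each vertex in
distinct directions. We orient them by increasing $\theta$. The loops
$\Gamma_e=G_0\cup G_e$, $1\leq e\leq d$, form a basis of $H_1(S)$.

Let $\cT=S\times\mathbb B$, where $\mathbb B$ is the closed unit ball of
$\RR^{n-2}$ (a point if $n=2$). We write $(s,w)$ for its points and put
$\cT_e=B_e\times\mathbb B$. We embed $\cT$ in $M$ as follows.
\begin{itemize}
\item[(a)] If $d\leq b_1(M)$, the classes $[\Gamma_1],\dots,[\Gamma_d]$ are
independent in $H_1(M;\RR)$.
\item[(b)] If $d=b_1(M)+1$, the classes $[\Gamma_1],\dots,[\Gamma_{d-1}]$ are
independent and $[\Gamma_d]=[\Gamma_{d-1}]$.
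\end{itemize}
Let us check that this is possible. For $n\geq3$, embed the ball
$(Q^-\cup B_0\cup Q^+)\times\mathbb B$ in a chart. By general position, add
disjoint arcs $G_e$ so that the loops $\Gamma_e$ have the required classes.
Passing to squares, we may choose these loops to preserve the orientation.
Then the normal frames at the two ends of each arc extend along it, and the
arcs thicken to the sets $\cT_e$. For $n=2$ we are in case (a). The
intersection matrix of the $\Gamma_e$ in $S$ is $\pm\Omega$, which is
invertible. So $S$ has genus $d/2$ and one boundary component. A closed
surface with $b_1\geq d$ has the orientable surface of genus $d/2$ as a
connected summand, and this gives the embedding.

\subsubsection{The metric}
Choose a metric on $S$ equal to $d\theta^2+dy^2$ on the rectangles. Call
$\{|\theta|\leq\ell_e\}$ the \emph{core} of $B_e$, or of $\cT_e$. Let
$\kappa$ be the length of the part of $G$ outside the cores. We can stretch
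the rectangles without changing $\kappa$, and we take
\[
\ell=5\kappa+10,\qquad \ell_{d-1}=2\ell,\qquad \ell_e=\ell\ \ (e\neq d-1).
\]
Let $g_0$ be a metric on $M$ which equals the product metric on $\cT$. We
write $|\cdot|_0$ and $d_0$ for its norm and distance. Fix
$0<\eta\leq\frac1{100}$ with $2\eta<d_0(G,\partial\cT)$.

Choose a subspace $\cH\subset H^1(M;\RR)$ which is in perfect duality with
the span of the classes $[\Gamma_e]$. Choose smooth closed representatives
$\omega_c$ depending linearly on $c\in\cH$. There are constants $C_1,C_2$
with the following properties.
\begin{itemize}
\item If $c\in\cH$ and $|\langle c,[\Gamma_e]\rangle|$ is at most five times
the length of $\Gamma_e$ for every $e$, then $|\omega_c|_0\leq C_1$ on $M$.
\item A continuous function on $G$ which is $(5+C_1)$-Lipschitz along the
edges is $C_2$-Lipschitz for $d_0$.
\end{itemize}
Fix $R\geq\max\{3,2(C_1+C_2)\}$, and then $\delta>0$ with $41R\delta<\eta$.

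\subsubsection{The potential}
Let $W\colon S\to[0,4]$ be smooth, equal to $4$ on $B_d$ and to $0$ on the
other rectangles. Let $\chi\colon S\to[0,1]$ be smooth, equal to $0$ on $G$
and to $1$ outside the $\delta$-neighborhood of $G$, and depending only on
$y$ on each rectangle. Put $U_S=W+(R^2-W)\chi$.

Embed $TS$ in a Euclidean space, and let $X$ be the Euler--Lagrange vector
field of $\frac12|\dot s|^2+U_S(s)$. Let $\Lambda\geq1$ be a Lipschitz
constant of $X$ on $\{|\dot s|\leq3R\}$. Fix
$K\geq\max\{2\Lambda+1,2R/\delta\}$. Finally, let $U_0$ be a smooth function
on $M$ such that
\[
U_0(s,w)=U_S(s)+\tfrac12K^2|w|^2\ \text{ on }\cT,\qquad
U_0\geq R^2\ \text{ outside }\cT .
\]

\subsubsection{The open set}
The set $\cO$ will be a $C^2$-neighborhood of $(g_0,U_0)$. For
$(g,U)\in\cO$, call a class $c$ \emph{admissible} if $c\in\cH$ and
$E:=\alpha(c)\in[\frac12,\frac92]$. Put
\[
\rho_0=\sqrt{2(E+U_0)}\geq1,\qquad
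\Len_0(\gamma)=\int\rho_0|\dot\gamma|_0\,dt .
\]
On $\cT_e$ we have $\rho_0\geq\sigma_e$, with equality on $G$, where
\[
\sigma_d=\sqrt{2E+8},\qquad \sigma_e=\sqrt{2E}\ \ (e\neq d).
\]
On all of $G$ we have $\rho_0\leq\sqrt{17}$. Let $\varepsilon=\eta/(20\ell)$,
so that $2\varepsilon\ell_e\sigma_e\leq\eta$ for every $e$. We take $\cO$ so
small that $\alpha(0)<\frac12$ and that, for all $E\in[\frac12,\frac92]$:
\begin{itemize}
\item[(O1)] $(1-\varepsilon)\Len_0\leq\Len\leq(1+\varepsilon)\Len_0$ and
$\rho^2\geq(1-\varepsilon)\rho_0^2$;
\item[(O2)] the Euler--Lagrange solutions of energy $E$ satisfy
$|\ddot\theta|\leq\frac1{10}$ in each $\cT_e$.
\end{itemize}
The second condition can be met because $\ddot\theta=0$ for $(g_0,U_0)$. We
will shrink $\cO$ once more, in Lemma~\ref{l.planar}.

In what follows $(g,U)\in\cO$. For an admissible class $c$, we denote by
$\xi=\omega_c+du$ a calibrating form. By (O1), $|\xi|_0\leq5$ on $G$. By
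\eqref{e.calib} and (O1), a local primitive of $\xi$ increases at rate at
least $\frac12$ along $c$-curves.

\subsection{Confinement near the graph}

\begin{lemm}\label{l.confine}
Let $c$ be admissible. Every point of a $c$-curve is joined to $G$ by a path
of weighted length less than $\eta$. This path has $g_0$-length less than
$2\eta$. In particular, $c$-curves lie in the interior of $\cT$.
\end{lemm}

\begin{proof}
Since $|\xi|_0\leq5$ on $G$, we have $|\omega_c|_0\leq C_1$ on $M$. Hence
$u|_G$ is $C_2$-Lipschitz for $d_0$.

Let $N=\{U_0<R^2\}\subset\cT$. A point $(s,w)\in\overline N$ has
$|w|\leq\delta$, and $s$ is within distance $\delta$ of $G$. Join it radially
to $(s,0)$, and then to $G$ inside $S$. This path has $g_0$-length at most
$2\delta$. On it $U_0\leq R^2$, so $\rho_0\leq2R$. Thus its weighted length
is at most $5R\delta$, and the values of $u$ at its ends differ by at most
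$5R\delta+2C_1\delta\leq7R\delta$. Consequently
\begin{equation}\label{e.osc}
|u(x)-u(x')|\leq C_2\,d_0(x,x')+18R\delta\qquad(x,x'\in\overline N).
\end{equation}

Consider an arc of a $c$-curve outside $N$, from $x$ to $x'$, with
$g_0$-length $l$ and weighted length $\hat l$. Outside $N$ we have
$\rho_0\geq\sqrt2R$, so $\hat l\geq Rl$. By \eqref{e.calib},
\[
\hat l=\int\omega_c+u(x')-u(x)\leq C_1l+u(x')-u(x).
\]
As $C_1l\leq\hat l/2$ and $u$ is bounded, the duration of such an arc is
bounded. A maximal arc outside $N$ therefore has both ends in $\overline N$.
For it, \eqref{e.osc} gives
\[
\hat l\leq(C_1+C_2)l+18R\delta\leq\hat l/2+18R\delta,
\]
so $\hat l\leq36R\delta$. Hence every point of the $c$-curve is joined to $G$
by a path of weighted length at most $41R\delta<\eta$. The remaining
assertions follow from (O1) and the choice of $\eta$.
\end{proof}

\subsection{Fluxes and the direction of travel}

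Let $\zeta_e$ be a closed form on $\cT$ which vanishes outside
$\{|\theta|\leq1\}\subset\cT_e$ and equals $b(\theta)\,d\theta$ there, where
$b\geq0$ is a bump function of integral one. For $c$ admissible and
$\mu\in\fM(c)$, define the \emph{fluxes}
\[
F_e(\mu)=\int\zeta_e\,d\mu,\qquad F(\mu)=(F_1(\mu),\dots,F_d(\mu)).
\]
The forms $\zeta_1,\dots,\zeta_d$ give the basis of $H^1(\cT;\RR)$ dual to
the loops $\Gamma_e$. Therefore
\begin{equation}\label{e.rot}
\rot(\mu)=\sum_{e=1}^dF_e(\mu)[\Gamma_e],\qquad
F_0(\mu)=\sum_{e=1}^dF_e(\mu).
\end{equation}
Let $A_e$ be the integral of $\xi$ along the part of $G_e$ in the core of
$B_e$. By \eqref{e.calib} and (O1),
\begin{equation}\label{e.upper}
A_e\leq2\ell_e\sigma_e+\eta .
\end{equation}

\begin{lemm}\label{l.forward}
Let $c$ be admissible and $0\leq e\leq d$. Suppose that $F_e(\mu)>0$ for some
$\mu\in\fM(c)$. Then:
\begin{enumerate}
\item $A_e\geq2\ell_e\sigma_e-23\eta$;
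\item every $c$-curve has $\dot\theta>0$ whenever it meets
$J_e\times\mathbb B$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\Phi$ be a primitive of $\xi$ on $\cT_e$, and let $\phi(\theta)$ be its
value at the point of $G$ with coordinate $\theta$. Let $x$ be a point of a
$c$-curve in the core of $\cT_e$. The path given by Lemma~\ref{l.confine}
stays in $\cT_e$ and changes $\theta$ by less than $2\eta$. Hence
\begin{equation}\label{e.close}
|\Phi(x)-\phi(\theta(x))|\leq\eta+5\cdot2\eta=11\eta .
\end{equation}

By Birkhoff's theorem, the integral of $\zeta_e$ tends to $+\infty$ along
some $c$-curve. Each visit of this curve to $\{|\theta|<\ell_e\}$ has bounded
duration, because $\Phi$ is bounded. It contributes $1$, $0$ or $-1$ to the
integral. So some visit goes from $\theta=-\ell_e$ to $\theta=\ell_e$. The
increment of $\Phi$ during this visit equals its weighted length, which is at
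least $2\ell_e\sigma_e-\eta$. With \eqref{e.close}, this proves (1).

On every subinterval $[\theta_1,\theta_2]$ of the core we have
$\phi(\theta_2)-\phi(\theta_1)\leq\sigma_e(\theta_2-\theta_1)+\eta$. Apply
this to $[0,\theta]$ if $\theta\geq0$. If $\theta<0$, apply it to
$[-\ell_e,\theta]$ and $[0,\ell_e]$, and use (1). In both cases we obtain
\begin{equation}\label{e.slope}
\phi(\theta)-\phi(0)\leq\sigma_e\theta+25\eta\qquad(|\theta|\leq\ell_e).
\end{equation}

Now take a $c$-curve which meets $J_e\times\mathbb B$ at time $0$. Follow it
until the time $\tau$ at which $\Phi$ has increased by $\sigma_e$. By (O1)
and $\rho_0\geq\sigma_e\geq1$, this arc has $g_0$-length at most $2$, so it
stays in the core, and $\tau\leq2$. By \eqref{e.close} and \eqref{e.slope} we
have $\sigma_e\leq\sigma_e\theta(\tau)+47\eta$. Thus $\theta(\tau)>\frac12$.
If $\dot\theta(0)\leq0$, then (O2) would give
$\theta(\tau)\leq\tau^2/20\leq\frac15$. This proves (2).
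\end{proof}

\subsection{Absence of crossings in the ribbon}

\begin{lemm}\label{l.planar}
If $\cO$ is small enough, then for every admissible $c$ the map
$\tM(c)\to S$, $(x,v)\mapsto s(x)$, is injective.
\end{lemm}

\begin{proof}
For $n=2$ this is the graph property. Let $n\geq3$. Over $\cT$ we use the
variables $p=(s,\dot s)$ and $a^\pm=\dot w\pm Kw$. The Euler--Lagrange
equation of $(g,U)$ reads
\[
\dot p=X(p)+Y^0,\qquad \dot a^\pm=\pm Ka^\pm+Y^\pm ,
\]
where $Y^0$ and $Y^\pm$ are functions of $(p,a^+,a^-)$ which vanish for
$(g,U)=(g_0,U_0)$. Fix a compact set containing, for all $(g,U)\in\cO$, the
states over $\cT$ of energy at most $\frac92$. Let $\beta\in(0,\frac12)$, to
be chosen below. If $\cO$ is small, then on this compact set $Y^0$ and
$Y^\pm$ are bounded by $\beta$ and are $\beta$-Lipschitz for the norm
$\max\{|p|,|a^+|,|a^-|\}$.

By Lemma~\ref{l.confine}, an orbit in $\tM(c)$ stays over $\cT$ for all
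times, so $a^\pm$ are bounded along it. The equations then give
$|a^\pm|\leq\beta/K$, and hence $K|w|\leq1$. So $U_0\leq R^2+\frac12$ along
the orbit. By the energy relation, $|\dot s|\leq3R$ if $\cO$ is small. Thus
we may use the Lipschitz constant $\Lambda$ of $X$.

Let $\Delta(t)=(\Delta p,\Delta a^+,\Delta a^-)(t)$ be the difference of two
orbits in $\tM(c)$, and put
\[
m=\sup_{t\in\RR}e^{-2\Lambda|t|}|\Delta(t)|<\infty .
\]
We write $\Delta a^+$ as an integral over the future and $\Delta a^-$ as an
integral over the past, by variation of constants. Since $K-2\Lambda\geq1$,
this gives
\[
|\Delta a^\pm(t)|\leq\beta m\,e^{2\Lambda|t|}.
\]
Gronwall's inequality gives
\[
|\Delta p(t)|\leq e^{2\Lambda|t|}\bigl(|\Delta p(0)|+\beta m\bigr).
\]
So $m\leq|\Delta p(0)|+\beta m$, and $m\leq2|\Delta p(0)|$. As
$w=(a^+-a^-)/(2K)$, we obtain
\[
|\Delta w(0)|\leq2\beta\,|\Delta p(0)| .
\]

Suppose that the two orbits have the same coordinate $s$ at time $0$. By
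Lemma~\ref{l.graph}, $|\Delta p(0)|\leq C_3|\Delta w(0)|$, where $C_3$ can be
fixed before $\beta$. Choosing $2\beta C_3<1$, we get $\Delta w(0)=0$. The two
base points coincide, and so do the velocities.
\end{proof}

\subsection{The choice of the cohomology class}

\begin{prop}\label{p.class}
Let $\lambda\in\RR^d$ have positive entries. There are an admissible class
$c$ and a measure $\mu\in\fM(c)$ such that $F(\mu)$ is a positive multiple of
$\lambda$. In case (a) we can require $\alpha(c)=\frac12$.
\end{prop}

\begin{proof}
Put $\Gamma_\lambda=\sum\lambda_e[\Gamma_e]\neq0$. For
$E\in[\frac12,\frac92]$, let $\cN(E)$ be the set of measures $\mu$ such that
$\rot(\mu)$ is a positive multiple of $\Gamma_\lambda$ and $\mu\in\fM(c)$ for
some $c\in\cH$ with $\alpha(c)=E$.

{\bf Step 1: The set $\cN(E)$ is not empty.}
The set $\{c\in\cH:\alpha(c)\leq E\}$ is compact and convex, and
$\alpha(0)<E$. Let $c$ maximize $\langle c,\Gamma_\lambda\rangle$ on it. Then
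$\alpha(c)=E$. By the Lagrange multiplier rule for convex functions, some
subgradient of $\alpha$ at $c$ coincides on $\cH$ with a positive multiple of
$\Gamma_\lambda$. This subgradient is $\rot(\mu)$ for some $\mu\in\fM(c)$. By
\eqref{e.rot} it lies in the span of the $[\Gamma_e]$, so it is equal to that
multiple of $\Gamma_\lambda$.

In case (a), the proposition now follows from \eqref{e.rot} with
$E=\frac12$. From now on we are in case (b).

{\bf Step 2: Convexity and compactness.}
Let $\mu,\mu'\in\cN(E)$, with classes $c,c'$. The subgradient inequalities at
$c$ and at $c'$ give $\langle c-c',\Gamma_\lambda\rangle=0$. Hence
$\int(L-\omega_{c'})\,d\mu=-E$, and $\mu\in\fM(c')$. So $\cN(E)$ is convex.

The set of pairs $(E,\mu)$ with $\mu\in\cN(E)$ is compact. Indeed, the
classes and the supports stay in compact sets. A limit measure is minimizing
for the limit class $c$, and its rotation vector is a non-negative multiple
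of $\Gamma_\lambda$. This vector is not zero, since $\alpha(c)>\alpha(0)$
shows that $0$ is not a subgradient at $c$.

{\bf Step 3: The extreme energies.}
Since $[\Gamma_d]=[\Gamma_{d-1}]$, the form $\xi$ has the same integral along
$G_d$ and $G_{d-1}$. Hence $|A_d-A_{d-1}|\leq5\kappa$. By \eqref{e.upper},
Lemma~\ref{l.forward}(1) and $5\kappa+24\eta\leq\ell$, we get
\begin{align*}
F_d(\mu)>0&\ \Longrightarrow\ 2\sigma_d\leq4\sigma_{d-1}+1,\\
F_{d-1}(\mu)>0&\ \Longrightarrow\ 4\sigma_{d-1}\leq2\sigma_d+1 .
\end{align*}
For $E=\frac12$ we have $(\sigma_{d-1},\sigma_d)=(1,3)$, so $F_d\leq0$ on
$\cN(\frac12)$. For $E=\frac92$ we have
$(\sigma_{d-1},\sigma_d)=(3,\sqrt{17})$, so $F_{d-1}\leq0$ on $\cN(\frac92)$.

{\bf Step 4: Conclusion.}
If $\mu\in\cN(E)$, then by \eqref{e.rot} there is $t>0$ such that
\[
F_e(\mu)=t\lambda_e\ \ (1\leq e\leq d-2),\qquad
F_{d-1}(\mu)+F_d(\mu)=t(\lambda_{d-1}+\lambda_d).
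\]
So the continuous affine function $\Psi=\lambda_{d-1}F_d-\lambda_dF_{d-1}$ is
negative on $\cN(\frac12)$ and positive on $\cN(\frac92)$. Consider the set
of $E$ for which $\Psi$ takes a non-positive value on $\cN(E)$, and the set
of $E$ for which it takes a non-negative value. Both are closed and
non-empty, and they cover $[\frac12,\frac92]$. So they have a common point
$E$. By convexity, $\Psi(\mu)=0$ for some $\mu\in\cN(E)$. For this measure
$F(\mu)=t\lambda$.
\end{proof}

\subsection{Interval exchanges as Mather sets}

\begin{proof}[Proof of Theorem~\ref{t.universal}]
Let $c$ and $\mu$ be given by Proposition~\ref{p.class}. By \eqref{e.rot},
all the fluxes $F_0(\mu),\dots,F_d(\mu)$ are positive. So, by
Lemma~\ref{l.forward}(2), every $c$-curve crosses the hypersurfaces
$J_e\times\mathbb B$ transversally and in the direction of increasing
$\theta$.

The form $\xi$ has a bounded primitive on each of the simply connected sets
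$D^\pm\times\mathbb B$. Hence a $c$-curve leaves each of them in bounded
time, forwards and backwards. It follows that a $c$-curve repeats the
following cycle: it enters $D^+\times\mathbb B$ through $J_0\times\mathbb B$,
passes to $D^-\times\mathbb B$ through some $J_e\times\mathbb B$ with
$e\geq1$, and comes back to $J_0\times\mathbb B$.

Thus the points of $\tM(c)$ over $J_0\times\mathbb B$ form a compact global
cross-section $Z$. The return time is continuous and the return map $P$ is a
homeomorphism. Let $Z_e$ be the compact set of points of $Z$ which cross
$J_e\times\mathbb B$ before returning. By Lemma~\ref{l.planar}, the
coordinate $y$ identifies $Z$ with a compact subset of $\RR$.

Take two distinct points of $Z$ and follow their orbits until they return. By
Lemma~\ref{l.planar}, their projections to $S$ give two disjoint paths across
the disc $D^+$, and then two disjoint paths across $D^-$. The endpoints of
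disjoint paths in a disc are not linked on its boundary. So the passage
through $D^+$ sends the order of $y$ on $J_0$ to the lexicographic order of
$(e,y)$ on $J_1\cup\dots\cup J_d$. The passage through $D^-$ sends the
lexicographic order of $(\pi(e),y)$ to the order of $y$ on $J_0$. This says
that $P$ is an ordered exchange of type $\pi$.

The flow on $\tM(c)$ is a suspension of $P$. So the measures
$\mu'\in\fM(c)$ correspond bijectively to the $P$-invariant probability
measures $\nu'$. The integral of $\zeta_e$ over one return is $1$ on $Z_e$
and $0$ elsewhere, for $e\geq1$. Therefore
\begin{equation}\label{e.kac}
F(\mu')\ \text{ is a positive multiple of }\ (\nu'(Z_e))_{1\leq e\leq d}.
\end{equation}
In particular, the measure $\nu$ corresponding to $\mu$ satisfies
$\nu(Z_e)=\lambda_e$. Proposition~\ref{p.minimal} gives the map $h$ and the
bijection between invariant measures. It also shows that all the measures in
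$\fM(c)$ have the same minimal support. By definition, this support is
$\tM(c)$.
\end{proof}

\subsection{Minimal Mather sets with several ergodic measures}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Take $d=2k$ and the symmetric permutation. Let $\cO$ be as above and
$(g,U)\in\cO$. Let $\lambda$ be given by Proposition~\ref{p.principle}, and
let $c$ be the class constructed in the proof of
Theorem~\ref{t.universal}. Then $\tM(c)$ is minimal and has exactly $k$
ergodic probability measures. By \eqref{e.kac} and
Proposition~\ref{p.minimal}, their flux vectors are positive multiples of the
frequency vectors of the ergodic measures of $T_\lambda$. So they form a
basis of a $k$-dimensional space $V\subset\RR^d$, and $\lambda\in V$.

We claim that the map $x\mapsto\sum x_e[\Gamma_e]$ is injective on $V$. In
case (a) it is injective on $\RR^d$. In case (b) its kernel is spanned by the
integer vector $x=(0,\dots,0,1,-1)$. If $x$ were in $V$, then \eqref{e.iso}
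would give $x^\top\Omega\lambda=0$. This is impossible, since $\Omega$ is
invertible and the entries of $\lambda$ are rationally independent. By
\eqref{e.rot}, the $k$ rotation vectors are independent. This proves (1) and
(2).

For (3), choose a closed form $\omega$ whose integrals $r_1,r_2$ against two
of the ergodic measures are different. For $i=1,2$, consider the set of
points of $\tM(c)$ at which $r_i$ is a limit point of the time averages of
$\omega$. It is an invariant $G_\delta$ set. It is non-empty by Birkhoff's
theorem, hence dense by minimality. On the intersection of the two sets the
averages do not converge.

The space $V$ only depends on the set $\tM(c)$. If the construction produced
only countably many Mather sets, Proposition~\ref{p.principle} would give a
vector $\lambda$ outside all the corresponding spaces $V$. The Mather set
obtained from this $\lambda$ would be a new one. So there are uncountably
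many. Being minimal, they are pairwise disjoint.

It remains to treat geodesic flows. If $b_1(M)\geq2k$ we are in case (a), and
all the classes above can be taken with $\alpha(c)=\frac12$. The metrics
\[
\hat g=(1+2U_0)\,g,\qquad (g,U_0)\in\cO,
\]
form a non-empty $C^2$-open set. The inequality
$\frac12|\xi|_g^2-U_0\leq\frac12$ is equivalent to $|\xi|_{\hat g}\leq1$. So
$L_{g,U_0}$ and $L_{\hat g,0}$ have the same set $\{\alpha\leq\frac12\}$,
hence the same boundary $\{\alpha=\frac12\}$, and the same calibrating forms
there. By the Maupertuis principle, the map $(x,v)\mapsto(x,v/\rho^2)$ sends
the flow of $L_{g,U_0}$ at energy $\frac12$ to the unit speed geodesic flow
of $\hat g$, up to a smooth positive change of time. It also matches the sets
\eqref{e.contact} of the two Lagrangians. Such a time change induces a
bijection between invariant probability measures which preserves supports and
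ergodicity, and multiplies rotation vectors by positive numbers. So the
Mather sets correspond, and (1) and (2) hold for $\hat g$. Property (3)
follows from them as above.
\end{proof}

\end{document}
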